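\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Adv}{Adv}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\obj}{obj}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\diag}{diag}
\newcommand{\pE}{\tilde{\mathbb E}}
\newcommand{\R}{\mathbb R}
\newcommand{\bits}{\{0,1\}}
\newcommand{\e}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sbm}{\mathrm{SBM}}
\newcommand{\tr}{^{\mathsf T}}

\title{Bayesian estimation below the Kesten--Stigum threshold:\\
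semidefinite programs need exponential size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that below the Kesten--Stigum threshold, semidefinite programs need size $2^{\Omega(n)}$ to detect communities in the sparse stochastic block model. The bound holds at every constant average degree, arbitrarily close to the threshold, and for both disjoint and overlapping communities. It covers all relaxations whose constraints are concentrated low-degree statistics of the graph, including $\Omega(n)$ levels of sum-of-squares. On graphs that do contain communities, these relaxations have solutions uncorrelated with the communities. The bound also covers the optimal value of every semidefinite program whose objective is a bounded linear function of the edges.

These results follow from a meta-theorem. Suppose that polynomials of degree $\Omega(N)$ cannot distinguish a planted distribution on $N$ bits from a product distribution. Then, after an arbitrarily small constant amount of noise, every semidefinite program of size $2^{o(N)}$ has pseudo-calibrated solutions. No symmetry or combinatorial structure is assumed.

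The proof reveals the input through a sequence of weak observations and shows, by an inequality for Schatten norms, that each observation nearly preserves positivity.
\end{abstract}

\tableofcontents

\section{Introduction}

In a \emph{Bayesian estimation problem}, a hidden parameter is drawn from a known prior, and we try to learn about it from random data that depend on it. Often there is a range of sample sizes in which exhaustive search succeeds and every known efficient algorithm fails. The standard example is community detection in the sparse stochastic block model. Efficient algorithms work above the \emph{Kesten--Stigum threshold} \cite{Mas14,MNS13,AS16}, and it is conjectured that none work below it \cite{DKMZ11}.

Hopkins and Steurer \cite{HS17} proposed low-degree polynomials as a way to locate such thresholds. They showed that polynomials of degree $n^{\Omega(1)}$ fail below the Kesten--Stigum threshold, and suggested that the problem there may take exponential time. Their method has since become the usual way to predict computational thresholds. What it implies about other algorithms is much less clear, and in general it does not rule out polynomial time \cite{BHJK25,Mao26}. The class of greatest interest in \cite{HS17} and its companion \cite{HKP17} is semidefinite programming. Lower bounds for sum-of-squares relaxations are guided by low-degree calculations through \emph{pseudo-calibration} \cite{BHK16}, but each has needed its own long proof of positive semidefiniteness.

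In this work we show that low-degree lower bounds of linear degree imply exponential lower bounds for semidefinite programs, with no loss in the location of the threshold. For the block model, this confirms the exponential prediction of \cite{HS17} for semidefinite programs.

\paragraph{Organization}
The rest of the introduction states the results and compares them with earlier work. Section~\ref{sec:tech} (Techniques) outlines the proof. Section~\ref{sec:warm} (Warmup) proves the main inequality, which concerns a single weak observation. Section~\ref{sec:meta} (Pseudo-calibration) iterates it to prove the meta-theorem. Section~\ref{sec:sbm} (Lower bounds) treats block models.

\subsection{A meta-theorem for semidefinite programs}

A semidefinite relaxation represents each candidate solution by a positive semidefinite matrix. We place no restriction on this representation.

\begin{definition}
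A \emph{lift} of size $r$ on a set $\Theta$ is a bounded measurable map $U$ from $\Theta$ to the $r\times r$ positive semidefinite matrices. Let $\cF_U$ be the space of functions on $\Theta$ spanned by the constant $1$ and the entries of $U$. A \emph{pseudo-expectation} for $U$ is a linear map $\pE\colon\cF_U\to\R$ with $\pE 1=1$ and $\pE U\succeq0$.
\end{definition}

The matrix $\pE U$ satisfies every affine equation that all the matrices $U(\theta)$ satisfy. So it is feasible for every semidefinite program in standard form for which they are all feasible. Sum-of-squares is the case $U(\theta)=v(\theta)v(\theta)\tr$, where $v$ lists monomials, with one more diagonal block for each inequality constraint.

A product distribution $Q$ on $\bits^N$ is \emph{$\omega$-balanced} if each bit has mean in $[\omega,1-\omega]$. A \emph{$\rho$-noisy copy} of $x$ is obtained by independently keeping each bit with probability $\rho$ and otherwise resampling it from $Q$. The \emph{degree-$D$ advantage} of a distribution $P$ is the quantity studied in \cite{HS17}:
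\[
\Adv_D(P,Q)=\max_{\deg f\le D}\frac{\E_P f}{(\E_Q f^2)^{1/2}}=\bigl\|(dP/dQ)^{\le D}\bigr\|_{L^2(Q)} .
\]

\begin{theorem}[Pseudo-calibration meta-theorem]\label{thm:meta}
For all $\omega\in(0,\frac12]$ and $\kappa,\rho\in(0,1)$ there are $c,C,N_0>0$ such that the following holds for $N\ge N_0$. Let $Q$ be $\omega$-balanced. Let $(\theta,x)$ have any joint distribution on $\Theta\times\bits^N$ such that the law $P$ of $x$ satisfies
\[
\Adv_{\kappa N}(P,Q)\le B\le e^{cN}.
\]
Let $y$ be a $\rho$-noisy copy of $x$, and let $U$ be a lift on $\Theta$ of size at most $e^{cN}$. Then there are a distribution $\tilde P$ on $\bits^N$ and pseudo-expectations $(\pE_y)_{y\in\bits^N}$ for $U$ with two properties.
\begin{enumerate}
\item[(a)] Suppose $g\colon\Theta\times\bits^N\to[-1,1]$ lies in $\cF_U$ as a function of $\theta$ and has degree at most $cN$ as a function of $y$. Then
\[
\Bigl|\E_{y\sim\tilde P}\pE_y\,g(\cdot,y)-\E g(\theta,y)\Bigr|\le e^{-cN}.
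\]
\item[(b)] $\|d\tilde P/dQ\|_{L^2(Q)}\le 2B$, and $\tilde P(A)\ge\bigl(Q(A)/(32B^2)\bigr)^C$ for every $A\subseteq\bits^N$.
\end{enumerate}
\end{theorem}

Part (a) says that the pseudo-expectations imitate the planted solution in all low-degree statistics. Part (b) says that for bounded $B$ they do so on typical \emph{null} instances, since $\tilde P$ and $Q$ are then mutually contiguous. The noise rate $1-\rho$ may be any positive constant, which is why sharp thresholds survive.

\paragraph{Comparison to earlier consequences of low-degree bounds}
Hopkins et al.~\cite{HKP17} showed that for robust planted problems, sum-of-squares is no stronger than the eigenvalues of low-degree \emph{matrix} polynomials. They conjectured that scalar polynomials of degree $O(t\log n)$ suffice to simulate degree-$t$ sum-of-squares, that is, polynomials of degree logarithmic in the size of the program. Theorem~\ref{thm:meta} establishes this relation between degree and size in the exponential regime, for all semidefinite programs. Hsieh et al.~\cite{HKK26} showed that a small advantage defeats symmetric statistics and constant-size subgraph counts after noise; see also \cite{CL26}.

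\paragraph{Comparison to size lower bounds}
Lee, Raghavendra and Steurer \cite{LRS15} proved the first superpolynomial lower bounds for general semidefinite relaxations, by lifting a known sum-of-squares lower bound. Exponential bounds have very recently been obtained for constraint satisfaction problems \cite{KL26} and for the matching polytope \cite{OAI26}. Theorem~\ref{thm:meta} needs no sum-of-squares lower bound as input, and it applies to the given random instances without any gadget.

\subsection{Detecting communities with semidefinite programs}

Let $(\mathcal T,\pi)$ be a probability space of labels, and let
\[
W(\sigma,\sigma')=1+\sum_{a=1}^{\nu}\lambda_a f_a(\sigma)f_a(\sigma'),\qquad \inf W>0,
\]
where $f_1,\dots,f_\nu$ are bounded, have mean zero, and are orthonormal in $L^2(\pi)$. The block model $\sbm(n,d,W)$ draws labels $\sigma_1,\dots,\sigma_n$ independently from $\pi$. It then includes each edge $uv$ in $G$ independently with probability $\frac dnW(\sigma_u,\sigma_v)$. The parameters $d,\pi,W$ are fixed as $n\to\infty$. With $\lambda=\max_a|\lambda_a|$, the model is \emph{below the Kesten--Stigum threshold} if $d\lambda^2<1$.

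The mixed-membership model of \cite{HS17} has $k$ communities, Dirichlet labels with overlap parameter $\alpha\ge0$, and $W=1+\epsilon(\langle\sigma,\sigma'\rangle-\frac1k)$ with $0<\epsilon<k$. The condition becomes $\epsilon^2d<k^2(\alpha+1)^2$, which is exactly the range conjectured there to be hard. Disjoint communities are the case $\alpha=0$.

We consider two ways to use a semidefinite program. The first is to look for a pseudo-labeling whose statistics match those of the true labeling.

\begin{definition}
A \emph{statistics program} of complexity $t$ consists of a lift $U$ on $\mathcal T^n$ of size at most $e^t$ and a vector-valued function $h(\sigma,G)$ with Euclidean norm $|h|\le e^t$. Each coordinate of $h$ must lie in $\cF_U$ as a function of $\sigma$ and have degree at most $t$ in the edge indicators of $G$. On input $G$, the program asks for a pseudo-expectation with $|\pE h(\cdot,G)|\le1$. A sequence of programs is \emph{complete} if $\E|h(\sigma,G)|^4\to0$ under $\sbm(n,d,W)$.
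\end{definition}

Completeness says that the true labeling is feasible with room to spare. For a typical coordinate of $h$, count the copies of a fixed labeled tree, subtract the mean, and divide by $\delta n$. Constraints of this kind underlie the local statistics hierarchy of Banks, Mohanty and Raghavendra \cite{BMR21}, which detects disjoint communities in polynomial time everywhere above the threshold.

We measure how well a labeling $\sigma$ agrees with a labeling $\tau$ by the overlap
\[
\ov(\tau,\sigma)=\sum_{a,b=1}^\nu\Bigl(\frac1n\sum_{u=1}^n f_a(\tau_u)f_b(\sigma_u)\Bigr)^2 .
\]
For a random labeling $\tau$ we have $\ov(\tau,\tau)\to\nu$. We assume that $\cF_U$ contains the products $f_b(\sigma_u)f_b(\sigma_v)$, so that $\pE\ov(\tau,\cdot)$ is defined. This can be arranged by adding a block of size $\nu n$.

\begin{theorem}[Main theorem on block models]\label{thm:stat}
Suppose $d\lambda^2<1$. There is $c>0$ such that every complete sequence of statistics programs of complexity at most $cn$ has the following properties.
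\begin{enumerate}
\item (Detection fails.) For $G\sim G(n,d/n)$, the program is feasible with probability $1-o(1)$.
\item (Estimation fails.) For $(\tau,G)\sim\sbm(n,d,W)$, with probability $1-o(1)$ the program has a feasible solution with $0\le\pE\ov(\tau,\cdot)\le n^{-1/2}$.
\end{enumerate}
\end{theorem}

There are $\binom{kn+t}{t}$ monomials of degree at most $t$ in the $kn$ membership variables. So Theorem~\ref{thm:stat} applies to sum-of-squares of degree $c'n$ for a constant $c'>0$.

The second way is to threshold an optimal value, as with relaxations of minimum bisection, maximum cut and modularity. An \emph{optimization program} of size $r$ has a nonempty feasible set $\mathcal K$, which is an affine slice of the cone of $r\times r$ positive semidefinite matrices and does not depend on $G$. Its value is
\[
\val(G)=\sup_{X\in\mathcal K}\obj_G(X),\qquad \obj_G(X)=\langle C_0,X\rangle+\sum_{e\in G}\langle C_e,X\rangle .
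\]
We assume $|\langle C_e,X\rangle|\le1$ and $|\langle C_0,X\rangle|\le n^2$ on $\mathcal K$.

\begin{theorem}[Optimal values]\label{thm:val}
Suppose $d\lambda^2<1$. For every $\delta>0$ there is $c>0$ such that for all large $n$, every optimization program of size at most $e^{cn}$ satisfies
\[
\Bigl|\E_{G\sim\sbm(n,d,W)}\val(G)-\E_{G\sim G(n,d/n)}\val(G)\Bigr|\le\delta n .
\]
Under both distributions, $\val(G)$ has variance $O(n)$.
\end{theorem}

The order of the exponent is optimal. Exhaustive search over partitions into $k$ communities is a program of size $2^{O(n)}$, and for large $k$ it succeeds well below the threshold \cite{BMNN16}.

\paragraph{Comparison to previous lower bounds for block models}
Low-degree lower bounds below the threshold appear in \cite{HS17,BBK21} for detection and in \cite{SW25} for estimation. For dense spiked matrices they have recently been extended to degree $o(n)$ \cite{FJSW26}. The published semidefinite lower bounds that we know for community detection and cuts in graphs of constant degree concern degree two \cite{MS16,BKM17,BMR21} or degree four \cite{MRX20}. For the related Sherrington--Kirkpatrick problem, sum-of-squares is known to fail at degree $n^{\Omega(1)}$ \cite{GJJ20}.

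\paragraph{What we do not prove}
Our results concern semidefinite programs, not all algorithms. Part 2 of Theorem~\ref{thm:stat} rules out every argument that all feasible solutions correlate with the communities, but not every rule for choosing among feasible solutions. Theorem~\ref{thm:meta} needs hardness at degree linear in $N$, so it does not settle the conjecture of \cite{HKP17} at polynomial size. The constants $c$ are extremely small.

\section{Techniques}\label{sec:tech}

This section is an overview. The proofs do not depend on it.

\subsection{Positivity against low-degree squares}
The planted distribution gives a matrix-valued density $\frac{dP}{dQ}(x)\,\E[U(\theta)\mid x]$. It is positive semidefinite everywhere, but it may be concentrated on instances that are extremely rare under $Q$. Its low-degree part $\Lambda$ has controlled norm, and $\E[a\tr\Lambda a]\ge0$ for all vector-valued polynomials $a$ of low degree. The difficulty in pseudo-calibration is that $\Lambda(x)$ itself need not be positive semidefinite.

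We view the noisy instance $y$ as partial information about $x$, and we reveal this information gradually. After each step we show that positivity against low-degree squares still holds under the \emph{posterior} distribution of $x$, at a somewhat lower degree. At the end we use only degree zero, which says that the conditional expectation given the observations is positive semidefinite. Revealing a point gradually is the idea of stochastic localization \cite{Eld13,CE22}.

\subsection{One weak observation}
We encode low-degree positivity by the operator of multiplication by $\Lambda$, damped by a factor $\eta^j$ on polynomials of degree $j$. Its negative eigenvalues are exponentially small. Theorem~\ref{thm:schatten} shows that the Schatten $q$-norm of its negative part controls the negative part of $\E[\Lambda\mid z]$, provided each bit is observed with signal-to-noise ratio $O(1/q)$. The inequality has no loss, so it tensorizes. It is in the spirit of matrix hypercontractivity \cite{BRW08} and uniform convexity of trace norms \cite{BCL94}. The difference is that only negative parts appear on both sides.

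The operator acts on a space of dimension at least $2^N$, and passing from its smallest eigenvalue to its Schatten norm costs a factor $\exp(Ne^{-q}/q)$. At degree $D$ we can afford this when $q=\log(N/D)$. So one step reveals information at a signal-to-noise ratio of order $1/\log(N/D)$.

\subsection{Many weak observations}
To reach a noise rate close to zero, the signal-to-noise ratios of the steps must add up to a large constant. The steps get weaker as the degree drops. However, each step divides the degree by only $O(\log(N/D))$. After $t$ steps we therefore have $\log(N/D)=O(t\log t)$, and the series $\sum_t 1/(t\log t)$ \emph{diverges}. A bounded number of steps suffices, and the final degree is still linear in $N$.

\subsection{From graphs to $O(n)$ balanced bits}
A sparse graph consists of $\binom n2$ very biased bits, to which the meta-theorem does not apply. We first reveal a random graph of large constant degree that is independent of the labels. We then regard the input as a random subgraph of it. This leaves $O(n)$ balanced bits, and it changes the signal-to-noise ratio by a factor arbitrarily close to $1$.

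\section{Warmup: a single weak observation}\label{sec:warm}

Let $\mu$ be a product measure of full support on $\bits^N$. For a scalar- or vector-valued function $a$, we write $a^{=j}$ and $a^{\le D}$ for its orthogonal projections in $L^2(\mu)$ to degree exactly $j$ and degree at most $D$. The bound $D$ need not be an integer. We write $\|a\|_q$ for the $L^q$ norm of the Euclidean length $|a|$, and we put
\[
\|a\|_{(t)}^2=\sum_j t^j\|a^{=j}\|_2^2 .
\]
For a symmetric matrix $X$, let $X_-\succeq0$ be its negative part and $\|X\|_{S_q}$ its Schatten norm.

\begin{definition}
An \emph{$\e$-weak observation} of $x\sim\mu$ is a vector $z\in\{\pm1\}^N$ whose coordinates are independent given $x$, with
\[
\Pr[z_i\mid x]=\tfrac12\bigl(1+z_i\xi_i(x_i)\bigr),\qquad \E_\mu\xi_i=0,\qquad|\xi_i|\le\e .
\]
Then $z$ is uniform, and the posterior $\mu_z$ is the product measure with density $\prod_i(1+z_i\xi_i)$ relative to $\mu$.
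\end{definition}

\begin{theorem}[Negative parts contract]\label{thm:schatten}
Let $q>2$ and $0<\eta<1$, and let $z$ be an $\e$-weak observation with $\e^2\le\eta^2/(48q)$. Let $\Lambda$ map $\bits^N$ to symmetric $m\times m$ matrices. On $L^2(\mu;\R^m)$, let $M$ be pointwise multiplication by $\Lambda$, let $\Gamma a=\sum_j\eta^ja^{=j}$, and let $H=\Gamma^{1/2}M\Gamma^{1/2}$. Then
\[
\E_z\Tr\bigl(\E[\Lambda(x)\mid z]_-\bigr)^q\le\Tr(H_-)^q .
\]
\end{theorem}

We will use the theorem in the following form.

\begin{corollary}\label{cor:weak}
Let $q>2$, $0<\gamma\le1$ and $\zeta\ge0$. Suppose $\E_\mu[a\tr\Lambda a]\ge-\zeta\|a\|_{(1/\gamma)}^2$ for all $a\colon\bits^N\to\R^m$. If $z$ is an $\e$-weak observation with $\e^2\le\gamma^2/(48e^2q)$, then
\[
\E_z\bigl\|\E[\Lambda(x)\mid z]_-\bigr\|_\op^q\le\zeta^q\,m\,\exp(Ne^{-q}).
\]
\end{corollary}

\begin{proof}
Take $\eta=\gamma/e$. The hypothesis says $H\succeq-\zeta J$, where $Ja=\sum_je^{-j}a^{=j}$. By monotonicity of eigenvalues, $\Tr(H_-)^q\le\zeta^q\Tr J^q=\zeta^qm(1+e^{-q})^N$.
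\end{proof}

The theorem rests on a lemma about fluctuations of the matrix square root.

\begin{lemma}\label{lem:sqrt}
Let $q,\eta,\e$ be as in Theorem~\ref{thm:schatten}, and let $p=q/(q-1)$. Let $Y\pm\Delta$ be positive definite, and let $\xi$ be a random variable with $\E\xi=0$ and $|\xi|\le\e$. Put $A=(Y+\xi\Delta)^{1/2}$ and $\bar A=\E A$. Then
\[
\Tr\Bigl(\bar A^2+\eta^{-1}\E(A-\bar A)^2\Bigr)^p\le\tfrac12\Tr(Y+\Delta)^p+\tfrac12\Tr(Y-\Delta)^p .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:schatten}]
First let $N=1$, and put $X_\pm=\E[(1\pm\xi)\Lambda]$. By duality of Schatten norms, it suffices to show
\[
-\tfrac12\Tr X_+Y_+-\tfrac12\Tr X_-Y_-\le\|H_-\|_{S_q}
\]
for all positive definite $Y_\pm$ with $\frac12\Tr Y_+^p+\frac12\Tr Y_-^p\le1$. (In $X_\pm$ and $Y_\pm$ the subscript is the value of $z$.) Write $Y_\pm=Y\pm\Delta$ and $A(x)=(Y+\xi(x)\Delta)^{1/2}$. The left side equals $-\E\Tr\Lambda A^2$.

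Define $\mathcal A\colon\R^m\to L^2(\mu;\R^m)$ by $(\mathcal Av)(x)=A(x)v$, and let $\mathcal B=\Gamma^{-1/2}\mathcal A$. Then
\[
-\E\Tr\Lambda A^2=-\Tr\mathcal A^*M\mathcal A=-\Tr H\mathcal B\mathcal B^*\le\|H_-\|_{S_q}\,\|\mathcal B^*\mathcal B\|_{S_p}.
\]
Since $\mathcal B^*\mathcal B=\bar A^2+\eta^{-1}\E(A-\bar A)^2$, Lemma~\ref{lem:sqrt} bounds the last factor by $1$.

For general $N$, let $H^{(j)}$ be the operator defined like $H$, on the coordinates $x_{j+1},\dots,x_N$, from the function $\E[\Lambda\mid z_1,\dots,z_j,x_{j+1},\dots,x_N]$. Thus $H^{(0)}=H$ and $H^{(N)}=\E[\Lambda\mid z]$. Fix $z_1,\dots,z_j$. For each value of $x_{j+1}$, let $X(x_{j+1})$ be the damped multiplication operator that this function defines on the coordinates $x_{j+2},\dots,x_N$. The damping operator is a tensor product over coordinates. So $H^{(j)}$ is the one-coordinate operator built from $X$, and $H^{(j+1)}=\E[(1+z_{j+1}\xi_{j+1})X]$. The case $N=1$ gives $\E_{z_{j+1}}\Tr(H^{(j+1)}_-)^q\le\Tr(H^{(j)}_-)^q$, and the theorem follows.
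\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sqrt}]
Note that $1<p<2$ and $\e\le\frac12$. Put $F_t=Y+t\Delta$ and $\phi(t)=\Tr F_t^p$, and let $\mathsf g=\frac12(\phi(1)+\phi(-1))-\phi(0)$. Let $S=\E(A-\bar A)^2$ and $Z=\bar A^2+\eta^{-1}S$. We must show $\Tr Z^p\le\phi(0)+\mathsf g$.

Since $\E A^2=Y$, we have $S\preceq Y$ and $Z=Y+(\eta^{-1}-1)S\preceq\eta^{-1}Y$. Convexity of $Z\mapsto\Tr Z^p$ and operator monotonicity of $t\mapsto t^{p-1}$ give
\begin{equation}\label{eq:s1}
\Tr Z^p\le\phi(0)+p\Tr Z^{p-1}(Z-Y)\le\phi(0)+p\eta^{-2}\Tr Y^{p-1}S .
\end{equation}
Let $L_t=\frac d{dt}F_t^{1/2}$. We have $S\preceq\E(A-Y^{1/2})^2$ and $A-Y^{1/2}=\int_0^\xi L_t\,dt$. By operator convexity of the square,
\begin{equation}\label{eq:s2}
\Tr Y^{p-1}S\le\e^2\max_{|t|\le1/2}\Tr Y^{p-1}L_t^2 .
\end{equation}

Fix $|t|\le\frac12$, so that $\frac12Y\preceq F_t\preceq\frac32Y$. Work in an eigenbasis of $F_t$, with eigenvalues $y_a$. There $(L_t)_{ab}=\Delta_{ab}/(\sqrt{y_a}+\sqrt{y_b})$, so
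\[
\Tr Y^{p-1}L_t^2\le2\Tr F_t^{p-1}L_t^2=2\sum_{a,b}\frac{y_a^{p-1}\Delta_{ab}^2}{(\sqrt{y_a}+\sqrt{y_b})^2}\le2\sum_{a,b}\Delta_{ab}^2\max(y_a,y_b)^{p-2}.
\]
The standard formula for the second derivative of a trace function is
\begin{equation}\label{eq:hess}
\phi''(t)=p\sum_{a,b}\Delta_{ab}^2\,\frac{y_a^{p-1}-y_b^{p-1}}{y_a-y_b},
\end{equation}
where the quotient is a derivative if $y_a=y_b$. By the mean value theorem, the quotient is at least $(p-1)\max(y_a,y_b)^{p-2}$. Hence
\begin{equation}\label{eq:s3}
\Tr Y^{p-1}L_t^2\le\frac{2\phi''(t)}{p(p-1)} .
\end{equation}

It remains to compare $\phi''(t)$ with $\mathsf g$. The quotient in \eqref{eq:hess} is a positive constant, depending only on $p$, times $\int_0^\infty\frac{u^{p-1}\,du}{(u+y_a)(u+y_b)}$. So $\phi''(t)$ is a positive constant times
\[
\int_0^\infty u^{p-1}\Tr\bigl[\Delta(u+F_t)^{-1}\Delta(u+F_t)^{-1}\bigr]\,du .
\]
For $|t'|\le\frac12$ we have $F_{t'}\preceq3F_t$, and hence $(u+F_t)^{-1}\preceq3(u+F_{t'})^{-1}$. The map $X\mapsto\Tr\Delta X\Delta X$ is monotone on positive semidefinite matrices, so $\phi''(t)\le9\phi''(t')$. Since $\phi''\ge0$ on $[-1,1]$,
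\begin{equation}\label{eq:s4}
\mathsf g=\frac12\int_{-1}^1(1-|t'|)\phi''(t')\,dt'\ge\frac12\cdot\frac34\cdot\frac{\phi''(t)}9=\frac{\phi''(t)}{24}.
\end{equation}
Combining \eqref{eq:s1}, \eqref{eq:s2}, \eqref{eq:s3} and \eqref{eq:s4}, and using $1/(p-1)=q-1$, we get
\[
\Tr Z^p\le\phi(0)+48\e^2\eta^{-2}(q-1)\,\mathsf g\le\phi(0)+\mathsf g.\qedhere
\]
\end{proof}

\section{Pseudo-calibration from many weak observations}\label{sec:meta}

\subsection{Main lemmas and proof of the meta-theorem}

We state three lemmas, deduce Theorem~\ref{thm:meta}, and then prove the lemmas. The first lemma puts an arbitrary lift in a well-conditioned form. Its proof is the usual construction of a barycentric spanner \cite{AK08}. For $w\in\R^s$ let $m(w)=\sum_jw_j$, and let $w^\circ=(\frac1s,\dots,\frac1s)$.

\begin{lemma}[Normal form]\label{lem:normal}
Let $U$ be a lift of size $r$, and let $s=\dim\cF_U\le2r^2$. There are points $\theta_1,\dots,\theta_s\in\Theta$, a map $\mathbf c\colon\Theta\to\R^s$, and a linear map $V$ from $\R^s$ to symmetric $R\times R$ matrices, with $R\le5r^2$, such that:
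\begin{enumerate}
\item $f(\theta)=\sum_j\mathbf c_j(\theta)f(\theta_j)$ for all $f\in\cF_U$, and $V(\mathbf c(\theta))\succeq0$, for every $\theta$;
\item $V(w^\circ)=I$, and $\|V(w)\|_\op\le3s|w|$ for all $w$;
\item $V(w)$ is block diagonal. One block is positive semidefinite if and only if $\sum_jw_jU(\theta_j)\succeq0$. The others are fixed positive multiples of the $2s$ scalars $2m(w)\pm w_j$.
\end{enumerate}
\end{lemma}

\begin{definition}
A function $w\colon\bits^N\to\R^s$ is \emph{$D$-positive under $\mu$} if $\E_\mu[a\tr V(w)a]\ge0$ for all $a\colon\bits^N\to\R^R$ of degree at most $D$.
\end{definition}

The second lemma carries positivity through one observation.

\begin{lemma}[One round]\label{lem:round}
For every $\omega_1\in(0,\frac12]$ there are $a_0\in(0,1)$ and $A_0\ge4$ with the following property. Let $\ell\ge3$, $D=e^{-\ell}N$ and $D'=D/(A_0\ell)$, and assume $12s^{3/2}R^{1/2}\le e^D$. Let $z$ be an $\e$-weak observation of $x\sim\mu$ with $\e^2\le a_0/\ell$, where $\mu$ and all posteriors $\mu_z$ are $\omega_1$-balanced. Let $w$ be $D$-positive under $\mu$, and put $\beta=\|m(w)^{\le2D}\|_2$. Then there are numbers $\delta(z)\ge0$ with
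\[
\bigl(\E_z\delta(z)^2\bigr)^{1/2}\le\beta e^{-D}
\]
such that $w^{\le D}+\delta(z)w^\circ$ is $D'$-positive under $\mu_z$ for every $z$. Both projections are taken under $\mu$.
\end{lemma}

The third lemma says that enough weak observations determine a noisy copy.

\begin{lemma}[Simulating noise]\label{lem:sim}
Let $Q$ be $\omega$-balanced, let $\rho_1\in(0,1)$, and put $\omega_1=(1-\rho_1)\omega^2/4$. Let $\e_0,\dots,\e_{T-1}\in(0,1)$ satisfy $\sum_t\e_t^2\ge\omega_1^{-2}$. There is a random procedure, acting independently on each coordinate of $x$, that produces $z_1,\dots,z_T$ and $y'$ such that:
\begin{enumerate}
\item for $x\sim Q$, the law $\mu_t$ of $x$ given $z_1,\dots,z_t$ is an $\omega_1$-balanced product measure;
\item given $z_1,\dots,z_t$, the vector $z_{t+1}$ is an $\e_t$-weak observation of $x\sim\mu_t$;
\item $y'$ is computed from $z_1,\dots,z_T$ and independent randomness;
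\item for every $x$, the vector $y'$ is distributed as a $\rho_1$-noisy copy of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:meta}]
\emph{Parameters.} Put $\rho_1=\sqrt\rho$. Take $\omega_1$ from Lemma~\ref{lem:sim} and $a_0,A_0$ from Lemma~\ref{lem:round}. Define
\[
\ell_0=\max\{3,\log(2/\kappa)\},\qquad\ell_{t+1}=\ell_t+\log(A_0\ell_t),\qquad D_t=e^{-\ell_t}N,\qquad\e_t^2=a_0/\ell_t .
\]
Then $D_{t+1}=D_t/(A_0\ell_t)$ and $\ell_t\to\infty$. By concavity,
\[
\log\log\ell_{t+1}-\log\log\ell_t\le\frac{\log(A_0\ell_t)}{\ell_t\log\ell_t}\le\frac{1+\log A_0}{\ell_t}.
\]
Therefore $\sum_t1/\ell_t=\infty$. Fix $T$ with $\sum_{t<T}\e_t^2\ge\omega_1^{-2}$, and put $c=e^{-\ell_T}/10$. These choices depend only on $\omega,\kappa,\rho$. Apply Lemma~\ref{lem:normal}. For large $N$ we have $12s^{3/2}R^{1/2}\le76r^4\le e^{D_T}$, so the size condition of Lemma~\ref{lem:round} holds in every round.

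\emph{The rounds.} We write $\E_0$ for expectation in the experiment that draws $x\sim Q$ and runs the procedure of Lemma~\ref{lem:sim}. Start with
\[
w_0(x)=\tfrac{dP}{dQ}(x)\,\E[\mathbf c(\theta)\mid x].
\]
Then $V(w_0(x))\succeq0$ for every $x$, so $w_0$ is $D_0$-positive under $Q$. Also $m(w_0)=dP/dQ$.

Suppose $w_t$ is a function of $x$, depending on $z_1,\dots,z_t$, that is $D_t$-positive under $\mu_t$. Let $\beta_t$ be the $L^2(\mu_t)$ norm of $m(w_t)^{\le2D_t}$, with projections taken under $\mu_t$. Lemma~\ref{lem:round} gives $\delta_{t+1}\ge0$ such that
\[
w_{t+1}=w_t^{\le D_t}+\delta_{t+1}w^\circ
\]
is $D_{t+1}$-positive under $\mu_{t+1}$. We have $\beta_{t+1}\le\|m(w_t)^{\le D_t}\|_{L^2(\mu_{t+1})}+\delta_{t+1}$, and $\mu_{t+1}$ averages to $\mu_t$. So
\[
\E\nolimits_0[\beta_{t+1}^2\mid z_1,\dots,z_t]^{1/2}\le(1+e^{-D_t})\beta_t .
\]
Since $\beta_0\le B$, for large $N$ we get $(\E_0\beta_t^2)^{1/2}\le2B$ for all $t\le T$. Hence
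\begin{equation}\label{eq:err}
\mathsf{err}:=\sum_{t=1}^T\E\nolimits_0\delta_t\le2TBe^{-D_T}\le2Te^{-9cN}.
\end{equation}

\emph{The pseudo-expectations.} Let $\bar w(y')=\E_0[w_T(x)\mid y']$. Because $y'$ is independent of $x$ given $z_1,\dots,z_T$, this is an average of the vectors $\E_{\mu_T}w_T$. Taking $a$ constant in the definition of positivity shows $V(\bar w)\succeq0$ everywhere. In particular $m(\bar w)\ge0$. Moreover $y'\sim Q$ and $|\E_{\mu_T}m(w_T)|\le\beta_T$, so $\|m(\bar w)\|_{L^2(Q)}\le2B$. Truncation preserves means, so $Z:=\E_Qm(\bar w)=1+\mathsf{err}$.

Let $T_{\rho_1}$ be the noise operator of $Q$, and put $w^*=T_{\rho_1}\bar w$. Then $V(w^*)\succeq0$ and $m(w^*)>0$ everywhere. Define
\[
\tilde P(y)=\frac{m(w^*(y))}ZQ(y),\qquad\pE_yf=\frac1{m(w^*(y))}\sum_jw_j^*(y)f(\theta_j).
\]
By part 3 of Lemma~\ref{lem:normal}, each $\pE_y$ is a pseudo-expectation for $U$.

\emph{Property (a).} Let $\mathbf g(y')\in[-1,1]^s$ have coordinates $(T_{\rho_1}g(\theta_j,\cdot))(y')$. They have degree at most $cN$. A $\rho$-noisy copy is a $\rho_1$-noisy copy of a $\rho_1$-noisy copy, so part 1 of Lemma~\ref{lem:normal} gives
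\[
\E g(\theta,y)=\E\nolimits_0\langle w_0(x),\mathbf g(y')\rangle .
\]
Given $x$ and $z_1,\dots,z_t$, the bits $y'_i$ are independent, and the law of $y_i'$ depends on $x$ only through $x_i$. So $\E_0[\mathbf g(y')\mid x,z_1,\dots,z_t]$ has degree at most $cN\le D_t$ in $x$. Replacing $w_t$ by $w_t^{\le D_t}$ therefore does not change $\E_0\langle w_t,\mathbf g(y')\rangle$. Adding $\delta_{t+1}w^\circ$ changes it by at most $\E_0\delta_{t+1}$. Finally, since $T_{\rho_1}$ is self-adjoint,
\[
\E\nolimits_0\langle w_T,\mathbf g(y')\rangle=\E_Q\langle\bar w,\mathbf g\rangle=\E_{y\sim Q}\sum_jw_j^*(y)g(\theta_j,y)=Z\E_{y\sim\tilde P}\pE_yg(\cdot,y).
\]
The error in (a) is thus at most $2\,\mathsf{err}$, which is at most $e^{-cN}$ for large $N$ by \eqref{eq:err}.

\emph{Property (b).} We have $d\tilde P/dQ=T_{\rho_1}\varphi$, where $\varphi=m(\bar w)/Z\ge0$ has mean $1$ and $\|\varphi\|_2\le2B$. This gives the norm bound. By the Paley--Zygmund inequality, $A'=\{\varphi\ge\frac12\}$ has $Q(A')\ge1/(16B^2)$. By Fact~\ref{fact:rev}, with $C=1/(1-\sqrt{\rho_1})\ge1$,
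\[
\tilde P(A)\ge\tfrac12\E_Q[\mathbf 1_A\,T_{\rho_1}\mathbf 1_{A'}]\ge\tfrac12\bigl(Q(A)Q(A')\bigr)^C\ge\bigl(Q(A)/(32B^2)\bigr)^C.\qedhere
\]
\end{proof}

\subsection{Proofs of lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
Let $b_1,\dots,b_s$ be a basis of $\cF_U$. The determinant $\det[b_i(\theta_j)]$ is bounded on $\Theta^s$ and not identically zero. Choose $\theta_1,\dots,\theta_s$ for which its absolute value is at least half the supremum. By Cramer's rule, $f(\theta)=\sum_j\mathbf c_j(\theta)f(\theta_j)$ for all $f\in\cF_U$, with $|\mathbf c_j|\le2$. Taking $f=1$ gives $m(\mathbf c(\theta))=1$. Define the block diagonal matrix
\[
\widehat U(w)=\Bigl(\sum_jw_jU(\theta_j)\Bigr)\oplus\diag\bigl(2m(w)+w_j\bigr)_j\oplus\diag\bigl(2m(w)-w_j\bigr)_j .
\]
Then $\widehat U(\mathbf c(\theta))\succeq0$. Comparing blocks shows $\pm\widehat U(w)\preceq3s\|w\|_\infty\widehat U(w^\circ)$. In particular, every $\widehat U(w)$ vanishes on the kernel of $\widehat U(w^\circ)$. Restrict to the range of $\widehat U(w^\circ)$ and let $V(w)=\widehat U(w^\circ)^{-1/2}\widehat U(w)\widehat U(w^\circ)^{-1/2}$. Its size is at most $r+2s\le5r^2$.
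\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Let $h=3/\sqrt{\omega_1}$, so that $\|a\|_4\le\|a\|_{(h)}$ by Fact~\ref{fact:hyp}. Put $\gamma=h^{-9}e^{-32}$ and $a_0=\gamma^2/(48e^2)$. Choose $A_0\ge4$ so that for all $\ell\ge3$,
\[
\tfrac72\bigl(1+\ell+\log(A_0\ell)\bigr)+\log(4/\omega_1)\le A_0\ell .
\]
Let $n'$ be the number of subsets of $[N]$ of size at most $D'$. Since $n'\le(eN/D')^{D'}$ and $N/D'=A_0\ell e^\ell$, this choice gives
\begin{equation}\label{eq:dim}
n'^{\,7/2}(4/\omega_1)^{D'}\le e^D .
\end{equation}

\emph{Step 1: the norm of the truncation.} Let $f$ be a scalar polynomial of degree at most $D$ with $\|f\|_2=1$. Positivity of the scalar blocks of $V$ gives
\[
0\le\E\bigl[(2m(w)-w_j)(1+f)^2+(2m(w)+w_j)(1-f)^2\bigr]=4\E[m(w)(1+f^2)]-4\E[w_jf].
\]
Hence $\E[w_jf]\le\beta(1+\|f\|_4^2)\le2h^D\beta$. So $u=w^{\le D}$ satisfies $\|u_j\|_2\le2h^D\beta$ for each $j$, and
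\[
\bigl(\E\|V(u)\|_\op^2\bigr)^{1/2}\le b:=6s^{3/2}h^D\beta .
\]
Also $u$ is $D/2$-positive, because $u$ and $w$ have the same inner products with polynomials of degree at most $D$.

\emph{Step 2: a bound against all test functions.} Let $v(x)\in\bits^{n'}$ list the monomials $\prod_{i\in I}x_i$ with $|I|\le D'$. Define the $Rn'\times Rn'$ matrix
\[
\Lambda(x)=V(u(x))\otimes v(x)v(x)\tr,\qquad\text{so that}\quad\|\Lambda\|_\op\le n'\|V(u)\|_\op .
\]
Split an arbitrary $a\colon\bits^N\to\R^{Rn'}$ as $a=a_{\rm lo}+a_{\rm hi}$ with $a_{\rm lo}=a^{\le D/4}$. The function $(I\otimes v)\tr a_{\rm lo}$ has degree at most $D/4+D'\le D/2$, so $\E[a_{\rm lo}\tr\Lambda a_{\rm lo}]\ge0$. By H\"older's inequality,
\[
\E[a\tr\Lambda a]\ge\E[(a+a_{\rm lo})\tr\Lambda\,a_{\rm hi}]\ge-n'b\,\|a+a_{\rm lo}\|_4\|a_{\rm hi}\|_4 .
\]
Hypercontractivity gives $\|a+a_{\rm lo}\|_4\le2\|a\|_{(1/\gamma)}$ and $\|a_{\rm hi}\|_4\le(\gamma h)^{D/8}\|a\|_{(1/\gamma)}$. Since $(\gamma h)^{D/8}=h^{-D}e^{-4D}$, we get
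\[
\E[a\tr\Lambda a]\ge-\zeta\|a\|_{(1/\gamma)}^2,\qquad\zeta=12s^{3/2}n'\beta e^{-4D}.
\]

\emph{Step 3: the observation.} Let $\delta_0(z)=\|\E[\Lambda\mid z]_-\|_\op$. Apply Corollary~\ref{cor:weak} with $q=\ell$, so that $Ne^{-q}=D$. It gives
\begin{equation}\label{eq:d0}
(\E\delta_0^2)^{1/2}\le(\E\delta_0^q)^{1/q}\le\zeta\,(Rn'e^D)^{1/q}\le12s^{3/2}R^{1/2}n'^{\,3/2}\beta e^{-3D}.
\end{equation}

\emph{Step 4: positivity under the posterior.} Let $a\colon\bits^N\to\R^R$ have degree at most $D'$, with coefficient vector $\hat a\in\R^{Rn'}$ in the monomial basis. Then
\[
\E_{\mu_z}[a\tr V(u)a]=\hat a\tr\E[\Lambda\mid z]\,\hat a\ge-\delta_0(z)|\hat a|^2 .
\]
The orthonormal characters of $\mu_z$ of degree at most $D'$ are bounded by $\omega_1^{-D'/2}$. Hence $\max_x|a(x)|^2\le n'\omega_1^{-D'}\E_{\mu_z}|a|^2$. Each of the $n'$ monomial coefficients of $a$ is a signed sum of at most $2^{D'}$ values of $a$. Therefore
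\[
|\hat a|^2\le n'^{\,2}(4/\omega_1)^{D'}\E_{\mu_z}|a|^2 .
\]
Put $\delta(z)=n'^{\,2}(4/\omega_1)^{D'}\delta_0(z)$. Since $V(w^\circ)=I$, the function $u+\delta(z)w^\circ$ is $D'$-positive under $\mu_z$. By \eqref{eq:dim}, \eqref{eq:d0} and the assumption on $s$ and $R$, we have $(\E\delta^2)^{1/2}\le\beta e^{-D}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sim}]
We describe one coordinate. Let $p_t$ be the probability that $x=1$ given the first $t$ observations, so $p_0\in[\omega,1-\omega]$. Let $\psi(p)=\min(p-\omega_1,1-\omega_1-p)$. Generate $z_{t+1}$ using
\[
\xi(x)=\e_t\psi(p_t)\,\frac{x-p_t}{p_t(1-p_t)} .
\]
This function has posterior mean zero and is bounded by $\e_t$. Bayes' rule gives $p_{t+1}=p_t+z_{t+1}\e_t\psi(p_t)$, which stays in $[\omega_1,1-\omega_1]$. This proves parts 1 and 2.

The sequence $p_t$ is a martingale and $\psi$ is concave, so $\E\psi(p_t)$ is nonincreasing. Thus
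\[
\bigl(\E\psi(p_T)\bigr)^2\sum_t\e_t^2\le\sum_t\e_t^2\E\psi(p_t)^2=\E(p_T-p_0)^2\le1,
\]
and $\E\psi(p_T)\le\omega_1$. The guess $\hat x=\mathbf 1[p_T\ge\frac12]$ is wrong with probability $\E\min(p_T,1-p_T)\le2\omega_1$. So its error probabilities $e_0$ given $x=0$ and $e_1$ given $x=1$ are at most $2\omega_1/\omega=(1-\rho_1)\omega/2\le\frac14$.

Let $\chi=\rho_1/(1-e_0-e_1)\le2$. Set $y'=1$ with probability
\[
(1-\rho_1)p_0-e_0\chi\quad\text{if }\hat x=0,\qquad\rho_1+(1-\rho_1)p_0+e_1\chi\quad\text{if }\hat x=1 .
\]
The two numbers lie in $[0,1]$ and differ by $\chi$. It follows that $\Pr[y'=1\mid x]=\rho_1x+(1-\rho_1)p_0$, which proves parts 3 and 4.
\end{proof}

\section{Lower bounds for block models below the Kesten--Stigum threshold}\label{sec:sbm}

Throughout this section $d\lambda^2<1$. Choose $\rho_0<1$ close to $1$ and then $K$ large, so that $W^\sharp=1+(W-1)/\rho_0$ satisfies
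\[
W^\sharp\ge0,\qquad K\ge2\|W\|_\infty\|W^\sharp\|_\infty,\qquad\vartheta d\lambda^2<1,\quad\text{where }\vartheta=\frac1{\rho_0^2(1-\|W\|_\infty/K)} .
\]
To treat detection and estimation together, we fix a \emph{background kernel} $W_0$, which is either $1$ or $W$. Independently draw a labeling $\tau\sim\pi^n$ and a graph $G^+\sim G(n,Kd/n)$. Let $N$ be the number of edges of $G^+$, and identify the subgraphs of $G^+$ with $\bits^N$. For $e=uv$ put
\[
p_e=W_0(\tau_u,\tau_v)/K\in[\omega,\tfrac12],\qquad\omega=\inf W/K .
\]
Given $(\tau,G^+)$, we define three distributions on subgraphs, each of which keeps edges independently.
\begin{itemize}
\item $Q$ keeps $e$ with probability $p_e$.
\item $P$ draws a fresh labeling $\sigma\sim\pi^n$ and keeps $e=uv$ with probability $p_eW(\sigma_u,\sigma_v)$.
\item $P^\sharp$ is the same as $P$, with $W^\sharp$ in place of $W$.
\end{itemize}
Given $\sigma$, a $\rho_0$-noisy copy of a sample from $P^\sharp$ is a sample from $P$. Now average over $G^+$. If $W_0=1$, then $Q$ becomes $G(n,d/n)$ and $P$ becomes the block model with labels $\sigma$. If $W_0=W$, then $Q$ becomes the block model with labels $\tau$, and $P$ becomes a graph with two independent community structures.

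\begin{lemma}[Low-degree bound at linear degree]\label{lem:ld}
There are constants $\kappa_1,B_0>0$ such that for all large $n$,
\[
\E_{\tau,G^+}\Adv_{\kappa_1n}(P,Q)^2\le\E_{\tau,G^+}\Adv_{\kappa_1n}(P^\sharp,Q)^2\le B_0 .
\]
\end{lemma}

We prove the lemma at the end of the section. Note that $Kdn/4\le N\le Kdn$ with probability $1-o(1)$. We will apply Theorem~\ref{thm:meta} with $\kappa=\min\{\frac12,\kappa_1/(Kd)\}$, so that $\kappa N\le\kappa_1n$ on this event.

\subsection{Lower bound for detecting and estimating communities}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
Take $W_0=1$ for part 1 and $W_0=W$ for part 2. Let the vector $b(\sigma)$ list a basis of $\cF_U$ and the functions $f_a(\sigma_u)$. The lift $U'=U\oplus bb\tr$ has size at most $e^{3cn}$ for large $n$. Define
\[
g(\sigma,G)=|h(\sigma,G)|^2+\sqrt n\,\ov(\tau,\sigma).
\]
For fixed $\tau$ and $G$, this is a sum of squares of linear forms in $b(\sigma)$. So it lies in $\cF_{U'}$, and every pseudo-expectation for $U'$ is nonnegative on each of its two terms. Since $1$ is a linear form in $b$, the Cauchy--Schwarz inequality gives $|\pE h|^2\le\pE|h|^2$. It therefore suffices to show that for $G\sim Q$, with probability $1-o(1)$ some pseudo-expectation for $U'$ has $\pE g(\cdot,G)\le1$.

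We first claim that $\E g(\sigma,G)=o(1)$ when $(\sigma,G)$ is drawn from $P$ and we also average over $(\tau,G^+)$. Since $\tau$ and $\sigma$ are independent, $\E\ov(\tau,\sigma)=\nu^2/n$. If $W_0=1$, then $(\sigma,G)$ follows the block model, and $\E|h|^2=o(1)$ by completeness. If $W_0=W$, then the joint law is symmetric in $\tau$ and $\sigma$. For $2c\le\kappa_1$, the polynomial $|h(\tau,\cdot)|^2$ has degree at most $\kappa_1n$. So
\begin{align*}
\E|h(\sigma,G)|^2=\E|h(\tau,G)|^2&\le\E_{\tau,G^+}\Bigl[\Adv_{\kappa_1n}(P,Q)\bigl(\E_Q|h(\tau,\cdot)|^4\bigr)^{1/2}\Bigr]\\
&\le B_0^{1/2}\bigl(\E_{\sbm}|h|^4\bigr)^{1/2}=o(1).
\end{align*}
This proves the claim. Let $\epsilon_n\to0$ be an upper bound on the square root of $\E g$.

Fix a constant $B\ge1$. Call $(\tau,G^+)$ \emph{good} if
\[
Kdn/4\le N\le Kdn,\qquad\Adv_{\kappa_1n}(P^\sharp,Q)\le B,\qquad\E[g\mid\tau,G^+]\le\epsilon_n .
\]
By Lemma~\ref{lem:ld} and Markov's inequality, this has probability at least $1-B_0/B^2-o(1)$. For a good pair, apply Theorem~\ref{thm:meta} with $\theta=\sigma$, $x\sim P^\sharp$, $\rho=\rho_0$ and the lift $U'$. Let $c_0$ and $C$ be its constants. If $c\le c_0Kd/12$, then the size of $U'$ and the degree of $g$ are within its limits, and $e^{-c_0N}\sup g=o(1)$. Part (a) gives
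\[
\E_{G\sim\tilde P}\pE_Gg(\cdot,G)\le\epsilon_n+o(1).
\]
Since $\pE_Gg\ge0$, the set $A$ of graphs with $\pE_Gg>1$ has $\tilde P(A)=o(1)$. By part (b), $Q(A)\le32B^2\tilde P(A)^{1/C}=o(1)$, uniformly over good pairs. The overall failure probability is at most $B_0/B^2+o(1)$. The constant $c$ does not depend on $B$, so we may let $B\to\infty$.
\end{proof}

\subsection{Lower bound for optimal values}

\begin{proof}[Proof of Theorem~\ref{thm:val}]
Changing one edge changes $\val$ by at most $1$. Changing one label changes the conditional expectation of $\val$ given the labels by $O(1)$. The variance bounds follow from the Efron--Stein inequality.

We pseudo-calibrate primal and dual solutions at once. Restrict all matrices to the span of the ranges of the matrices in $\mathcal K$. If this span is zero, then $\val=0$. Otherwise $\mathcal K$ now contains a positive definite matrix, so strong duality holds and the dual optimum is attained. Thus for every graph $x$ there are $X(x)\in\mathcal K$ and $S(x)\succeq0$ with
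\begin{equation}\label{eq:dual}
\obj_x(X(x))\ge\val(x)-1,\qquad\val(x)-\obj_x(X)=\langle S(x),X\rangle\quad\text{for all }X\in\mathcal K .
\end{equation}

Take $W_0=1$, and choose $\rho<1$ with $(1-\rho)Kd\le\delta/2$. Call $G^+$ \emph{good} if $Kdn/4\le N\le Kdn$ and $\Adv_{\kappa_1n}(P,Q)\le B:=n^{1/4}$. By Lemma~\ref{lem:ld}, this has probability $1-o(1)$. For good $G^+$, apply Theorem~\ref{thm:meta} with $\theta=x\sim P$ and the lift
\[
U(x)=X(x)\oplus S(x)\oplus\diag(x_e,1-x_e)_{e\in G^+}.
\]
It is small enough if $c$ is small. By \eqref{eq:dual}, the function $\val(x)$ lies in $\cF_U$. Define
\[
g_1(x,y)=\obj_y(X(x)),\qquad g_2(x,y)=\val(x)+\sum_{e\in G^+}(x_e+y_e-2x_ey_e).
\]
Both lie in $\cF_U$, have degree $1$ in $y$, and are $O(n^2)$. We claim that for every $y$,
\begin{equation}\label{eq:sand}
\pE_yg_1\le\val(y)\le\pE_yg_2 .
\end{equation}
The first inequality holds because $\pE_yX(x)\in\mathcal K$. For the second, let $\bar x=\pE_yx\in[0,1]^N$, and extend $\obj$ affinely to fractional graphs. Applying $\pE_y$ to the identity in \eqref{eq:dual} gives $\obj_{\bar x}(X)\le\pE_y\val(x)$ for all $X\in\mathcal K$. Also $\obj_y(X)\le\obj_{\bar x}(X)+\|\bar x-y\|_1$, and $\|\bar x-y\|_1=\pE_y\sum_e(x_e+y_e-2x_ey_e)$. This proves \eqref{eq:sand}.

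For a $\rho$-noisy copy $y$ of $x$ we have $\E\|x-y\|_1\le(1-\rho)N\le\delta n/2$. So $\E g_1$ and $\E g_2$ are both within $\delta n/2+1$ of $\E_P\val$. By part (a) and \eqref{eq:sand},
\[
\bigl|\E_{\tilde P}\val-\E_P\val\bigr|\le\delta n/2+O(1).
\]
Under $Q$ the standard deviation of $\val$ is at most $\sqrt N$. So part (b) and the Cauchy--Schwarz inequality give $|\E_{\tilde P}\val-\E_Q\val|\le2B\sqrt N=o(n)$. For every $G^+$ we have $|\E_P\val-\E_Q\val|\le N$. Since $\E N^2=O(n^2)$, the graphs $G^+$ that are not good contribute $o(n)$. Averaging over $G^+$ completes the proof.
\end{proof}

\subsection{Low-degree Fourier spectrum at linear degree}

The proof of Lemma~\ref{lem:ld} follows the overlap method of \cite{KWB19,BBK21}. We include it because we need linear degree and a background kernel.

\begin{proof}[Proof of Lemma~\ref{lem:ld}]
Noise shrinks Fourier coefficients, which gives the first inequality. Let $D=\kappa_1n$, and write $W_e(\sigma)=W(\sigma_u,\sigma_v)$ for $e=uv$. Expanding in the characters of $Q$,
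\[
\Adv_D(P^\sharp,Q)^2=\sum_{I\subseteq G^+,\ |I|\le D}\ \prod_{e\in I}\frac{p_e}{\rho_0^2(1-p_e)}\cdot\Bigl(\E_\sigma\prod_{e\in I}(W_e(\sigma)-1)\Bigr)^2 .
\]
A fixed set $I$ lies in $G^+$ with probability $(Kd/n)^{|I|}$. After averaging over $G^+$, the weight of an edge $e=uv$ is at most $\frac{\vartheta d}nW_0(\tau_u,\tau_v)$. All terms are nonnegative, so we may enlarge the sum to include repeated edges. With $\sigma'$ an independent copy of $\sigma$, this gives
\begin{gather*}
\E_{\tau,G^+}\Adv_D(P^\sharp,Q)^2\le\E\sum_{j\le D}\frac{\mathcal R^j}{j!},\\
\mathcal R=\frac{\vartheta d}n\sum_{u<v}W_0(\tau_u,\tau_v)\bigl(W(\sigma_u,\sigma_v)-1\bigr)\bigl(W(\sigma'_u,\sigma'_v)-1\bigr).
\end{gather*}

Put $f_0=1$ and $\lambda_0=1$. Let $i$ range over $\{0\}$ if $W_0=1$, and over $\{0,\dots,\nu\}$ if $W_0=W$. We have $|\lambda_i|\le1$ because $W$ is a Markov kernel. For $a,b\in[\nu]$ define
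\[
Z_{abi}=\frac1{\sqrt n}\sum_uf_a(\sigma_u)f_b(\sigma'_u)f_i(\tau_u).
\]
The vector $Z$ has fixed dimension. It is a normalized sum of independent bounded vectors with mean zero and identity covariance. Adding the diagonal terms $u=v$ to $\mathcal R$ shows $\mathcal R=\frac{\vartheta d}2\sum_{a,b,i}\lambda_a\lambda_b\lambda_iZ_{abi}^2+O(1)$. Hence
\[
|\mathcal R|\le\tfrac{\gamma_1}2|Z|^2+O(1),\qquad\gamma_1=\vartheta d\lambda^2<1 .
\]
Fix $\gamma_2\in(\gamma_1,1)$. Apply Bernstein's inequality to each direction in a fine finite net of the unit sphere. This gives constants $a_1,C_1>0$ such that
\[
\Pr[|Z|\ge t]\le C_1e^{-\gamma_2t^2/2}\qquad\text{for }0\le t\le a_1\sqrt n .
\]
On the event $|Z|\le a_1\sqrt n$, bound the sum over $j$ by $e^{|\mathcal R|}$. Integrating the tail bound shows that this event contributes $O(1)$. On the complement, use $|\mathcal R|\le C_2n$ for a constant $C_2\ge1$. The sum over $j$ is then at most $(eC_2/\kappa_1)^{\kappa_1n}$, which is at most $e^{\gamma_2a_1^2n/2}$ if $\kappa_1$ is small. So the complement contributes at most $C_1$.
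\end{proof}

\appendix
\section{Toolkit}

For a product measure $\mu$, the noise operator is $T_\rho f=\sum_j\rho^jf^{=j}$. Equivalently, $T_\rho f(x)$ is the mean of $f$ at a $\rho$-noisy copy of $x$.

\begin{fact}[Hypercontractivity]\label{fact:hyp}
If $\mu$ is $\omega$-balanced and $h=3/\sqrt\omega$, then every vector-valued function $a$ satisfies $\|a\|_4\le\|a\|_{(h)}$.
\end{fact}

\begin{proof}
The general hypercontractivity theorem \cite[Chapter~10]{OD14} states that $\|T_\rho f\|_4\le\|f\|_2$ for scalar $f$ when $\rho\le\omega^{1/4}/\sqrt3$. This is the scalar case. For vectors, $\|a\|_4^2=\|\sum_ka_k^2\|_2\le\sum_k\|a_k\|_4^2$.
\end{proof}

\begin{fact}[Reverse hypercontractivity]\label{fact:rev}
For every product measure $\mu$ on $\bits^N$, every $\rho\in(0,1)$, and all sets $A,A'$,
\[
\E_\mu[\mathbf 1_A\,T_\rho\mathbf 1_{A'}]\ge\bigl(\mu(A)\mu(A')\bigr)^{1/(1-\sqrt\rho)} .
\]
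\end{fact}

\begin{proof}
Mossel, Oleszkiewicz and Sen \cite{MOS13} prove that $\|T_\rho f\|_{p'}\ge\|f\|_p$ for $f\ge0$ whenever $p'<p<1$ and $\rho\le(1-p)/(1-p')$. Take $p=1-\sqrt\rho$ and $p'=p/(p-1)$. The reverse H\"older inequality gives $\E[\mathbf 1_A\,T_\rho\mathbf 1_{A'}]\ge\|\mathbf 1_A\|_p\|T_\rho\mathbf 1_{A'}\|_{p'}\ge\|\mathbf 1_A\|_p\|\mathbf 1_{A'}\|_p$.
\end{proof}

\end{document}
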